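\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage[hmargin=3.3cm,vmargin=2.5cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\ZZ{\mathbb{Z}}
\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\HH{\mathbf{H}}
\def\cA{\mathcal{A}}
\def\dd{\mathrm{d}}
\def\Ham{\operatorname{Ham}}
\def\Sym{\operatorname{Sym}}
\def\osc{\operatorname{osc}}
\def\Area{\operatorname{Area}}

\begin{document}

\title{Braids, curves and Hofer's metric on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two kinds of quasimorphisms are used to study Hamiltonian diffeomorphisms of $S^2$ and their action on curves: the Gambaudo--Ghys averages of braid invariants, and quasimorphisms that are Lipschitz in Hofer's metric. We show that the two families have the same restrictions to every finite set. This determines, in terms of the braiding of typical orbits, which diffeomorphisms have linear Hofer growth modulo commutators. We also prove that the asymptotic Hofer norm is an invariant of area-preserving topological conjugacy, and that every closed curve in a compact surface of genus zero has images which force large entropy throughout a large Hofer ball.
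\end{abstract}

\maketitle

\section{Introduction and results}

A Hamiltonian diffeomorphism $g$ of a surface is often studied through the way it moves simpler objects, such as curves or finite sets of points. Khanevsky~\cite{Kh1} asked how much of the dynamics of $g$ can be read off a pair of curves $(L,g(L))$, and gave two answers by unrelated methods. The braid averages of Gambaudo and Ghys~\cite{GG}, in the form due to Brandenbursky and Marcinkowski~\cite{BM}, show that a pair of essential curves may force large entropy. The Calabi quasimorphisms of Entov and Polterovich~\cite{EP} show that a pair of curves in the annulus may force $g$ to be Hofer-far from autonomous maps.

This division is typical of the subject. Quasimorphisms of the first kind have a clear dynamical meaning, but many of them are not even continuous in Hofer's metric~\cite{Kh2}. Those of the second kind control Hofer's metric, but they come from Floer theory and are hard to evaluate unless $g$ is of a special form. Our main result says that on the sphere the two kinds carry exactly the same information.

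\begin{thm}\label{t:main}
Let $Z$ be a finite subset of $\Ham(S^2)$. A real function on $Z$ extends to a Hofer-Lipschitz homogeneous quasimorphism if and only if it extends to a Gambaudo--Ghys quasimorphism.
\end{thm}

Thus every Hofer-Lipschitz homogeneous quasimorphism, whatever its origin, is determined by the braiding of Lebesgue-typical orbits. In the other direction, the theorem converts braiding into lower bounds for Hofer's norm, with no assumption on the diffeomorphism.

\begin{cor}\label{c:growth}
For $g\in\Ham(S^2)$ the following are equivalent.
\begin{enumerate}
\item[(a)] Some Gambaudo--Ghys quasimorphism does not vanish on $g$.
\item[(b)] There is $c>0$ such that, for all large $n$, the Hofer distance from $g^n$ to every product of at most $cn$ commutators is at least $cn$.
\end{enumerate}
In particular, (a) implies that the Hofer norm of $g^n$ grows linearly.
\end{cor}

The proof of Theorem~\ref{t:main} shows that the whole large-scale behavior of the sequence $g^n$ is encoded in its braids. Braids do not see the smooth structure, and this has the following consequence.

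\begin{thm}\label{t:top}
Suppose $f,g\in\Ham(S^2)$ are conjugate by a homeomorphism which preserves area and orientation. Then the Hofer distance between $f^n$ and $g^n$ is $o(n)$. In particular, $f$ and $g$ have the same asymptotic Hofer norm, and every Hofer-Lipschitz homogeneous quasimorphism takes the same value on them.
\end{thm}

Finally, we return to curves. The two conclusions of~\cite{Kh1} can be had at the same time, also on the surfaces without essential curves that were left open there. Call a Hamiltonian diffeomorphism \emph{$R$-chaotic} if its topological entropy is at least $R$ and it is not a product of fewer than $R$ autonomous maps.

\begin{thm}\label{t:chaos}
\begin{enumerate}
\item[(i)] Suppose that some Brandenbursky--Marcinkowski quasimorphism does not vanish on $g\in\Ham(S^2)$. Then there is $c>0$ such that, for all large $n$, every map within Hofer distance $cn$ of $g^n$ is $cn$-chaotic.
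\item[(ii)] Let $L$ be any simple closed curve in the interior of a compact connected symplectic surface $\Sigma$ of genus zero. There are $g\in\Ham(\Sigma)$ and $c>0$ such that, for all large $n$, every $f\in\Ham(\Sigma)$ with $f(L)$ within Hofer distance $cn$ of $g^n(L)$ is $cn$-chaotic.
\end{enumerate}
\end{thm}

By (ii), the orbit of $L$ has infinite Hofer diameter even when $L$ is a small displaceable circle. For a circle in the plane the diameter is finite~\cite{Us}.

The closest earlier work is that of Polterovich and Shelukhin~\cite{PS2}. They proved that the space of equators has infinite Hofer diameter, and found a map whose iterates escape linearly from the autonomous ones. Their examples braid four invariant disks. Their key estimate bounds the number of intersections of a Floer strip with the diagonal of a symmetric product, and so the number of half twists between two braids. We borrow this idea, which builds on~\cite{CHMSS,PS1}; see also~\cite{Mo}. The analogous statement on equators for fragmentation metrics is due to Jia and Webb~\cite{JW}. The Hofer growth of autonomous flows on $S^2$ was determined in~\cite{BFPS}. Topological invariance was known for particular Floer-theoretic quantities, such as barcodes~\cite{LSV} and link quasimorphisms~\cite{CHMSS}.

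The two directions of Theorem~\ref{t:main} have different proofs. One uses no Floer theory. We inflate $k$ random points into disks which fill the sphere, and obtain a homomorphism from the pure mapping class group to an ultrapower of $\Ham(S^2)$. Moser's argument and the law of large numbers show that the braid of $g$ is sent close to $g$ itself. For the other direction we add a braid invariant to the action filtration of link Floer homology. The links must be nested in a specific way for the defects to stay bounded as the number of components grows. The chords then equidistribute, and the Gambaudo--Ghys integral appears as a non-abelian counterpart of the Calabi property of~\cite{CHMSS}.

Two questions remain open here. We do not treat surfaces of positive genus. We also do not know whether linear Hofer growth alone implies condition (a) of Corollary~\ref{c:growth}. This is not formal, since a single commutator may have arbitrarily large norm~\cite{PS2}.

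\section{Definitions}\label{S:def}

The sphere is round and its area form $\omega$ has total area $1$. We write $\Ham=\Ham(S^2)$. The Hofer norm $\|g\|$ is the infimum of $\int_0^1\osc H_t\,\dd t$ over Hamiltonians generating $g$, and $d$ is the associated bi-invariant metric. The Hofer distance between two curves is the infimum of the norms of the maps that send one to the other. Topological entropy is denoted by $h(g)$. It vanishes on autonomous maps~\cite{You}.

The \emph{defect} of a function $\mu$ on a group is $\sup|\mu(fg)-\mu(f)-\mu(g)|$, and $\mu$ is a \emph{quasimorphism} if the defect is finite. Its homogenization $\lim\mu(g^n)/n$ differs from $\mu$ by at most the defect. Homogeneous quasimorphisms are invariant under conjugation and additive on commuting elements. If such a quasimorphism on $\Ham$ satisfies $|\mu|\le C\|\cdot\|$, then it is $C$-Lipschitz, as one sees by evaluating it on $f^ng^{-n}$.

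\medskip

For $k\ge4$ let $X_k$ be the space of ordered $k$-tuples of distinct points of $S^2$, with the product measure $\dd x$. Fix $z\in X_k$ and let $\Gamma_k$ be the pure mapping class group of $(S^2,z)$. A \emph{move} is a path in $X_k$ in which one point travels along an arc of a round circle. Join $z$ to each $x\in X_k$ by a bounded number of moves, depending semi-algebraically on $x$. Let $\pi_x$ be a diffeomorphism obtained by pushing $z$ along this path. For an orientation-preserving homeomorphism $g$ put
\[
\gamma(g,x)=[\pi_{gx}^{-1}\,g\,\pi_x]\in\Gamma_k,\qquad\text{so that}\qquad \gamma(fg,x)=\gamma(f,gx)\,\gamma(g,x).
\]
In the same way every path $p$ in $X_k$, closed up by the chosen paths, defines a class $[p]\in\Gamma_k$. We use two finiteness facts.
\begin{itemize}
\item Paths made of at most a given number of moves define only finitely many classes. Indeed, a semi-algebraic family of loops has finitely many components.
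\item If $g$ is a diffeomorphism, then $\gamma(g,\cdot)$ takes finitely many values and is locally constant off a closed null set. This is standard, see~\cite{GG,BM}.
\end{itemize}

A homogeneous quasimorphism $\psi$ on $\Gamma_k$ defines the \emph{Gambaudo--Ghys quasimorphism}
\[
r_\psi(g)=\lim_{n\to\infty}\frac1n\int_{X_k}\psi(\gamma(g^n,x))\,\dd x .
\]
It does not depend on the choices, and it differs from $\int\psi(\gamma(g,x))\,\dd x$ by at most the defect of $\psi$. Pulling $\psi$ back under a forgetful map $\Gamma_N\to\Gamma_k$ does not change $r_\psi$. Hence these quasimorphisms, taken for all $k$, form a vector space.

Bestvina and Fujiwara~\cite{BF} constructed non-zero homogeneous quasimorphisms $\psi$ on the mapping class group of a sphere with at least five punctures, such that $|\psi(\beta)|$ is bounded by a constant times the distance by which $\beta$ moves any vertex of the curve graph. They vanish on reducible classes, in particular on Dehn twists and half twists. For such $\psi$ we call $r_\psi$ a \emph{Brandenbursky--Marcinkowski quasimorphism}. We need the estimate behind~\cite{BM} in the following form.

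\begin{lem}\label{l:entropy}
For a Bestvina--Fujiwara quasimorphism $\psi$ there is $C$ such that, for all $g\in\Ham$ and all compact $Y\subset X_k$,
\[
\limsup_{n\to\infty}\frac1n\sup\{|\psi(\gamma(g^n,x))|\,:\,x\in Y,\ g^nx\in Y\}\le C\,h(g).
\]
\end{lem}

To see this, cover $Y$ by finitely many small open sets, and for each of them choose a round circle which is essential for all its configurations. If $c$ and $c'$ are the circles for $x$ and $g^nx$, their classes pulled back to $z$ lie in a finite set. The intersection number of $g^n(c)$ with $c'$ is at most a constant times the length of $g^n(c)$. By Yomdin's theorem~\cite{Yom} this length is at most $e^{n(h(g)+o(1))}$. The lemma follows, because distance in the curve graph is at most logarithmic in the intersection number~\cite{He}.

\section{Inflated points}\label{S:soft}

Fix an ultrafilter on the positive numbers $\delta$ which converges to $0$. Consider families $(f_\delta)$ in $\Ham$, defined for small $\delta$ and bounded in norm, with the pseudo-norm $\lim\|f_\delta\|$ taken along the ultrafilter. Dividing by the families of norm zero gives a group $\HH$ with a bi-invariant metric, still denoted by $d$. It contains $\Ham$ isometrically. A Hofer-Lipschitz homogeneous quasimorphism $\mu$ extends to $\HH$ as $\lim\mu(f_\delta)$, with the same defect and Lipschitz constant. The goal of this section is the following approximation.

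\begin{prop}\label{p:soft}
There are homomorphisms $\rho_k:\Gamma_k\to\HH$ such that, for every $g\in\Ham$,
\[
\varepsilon_k(g):=\limsup_{n\to\infty}\frac1n\int_{X_k}d\big(\rho_k\gamma(g^n,x),\,g^n\big)\,\dd x\ \longrightarrow\ 0\qquad\text{as }k\to\infty .
\]
\end{prop}

\subsection{Tools}

For $y\in S^2$ let $(a,\theta)\in[0,1]\times\RR/\ZZ$ be polar coordinates centered at $y$, with $\omega=\dd a\wedge\dd\theta$. The form $\alpha_y=(1-a)\,\dd\theta$ is smooth off $y$ and satisfies $\dd\alpha_y=-\omega$ there. Let $\sigma^\delta_y$ be a non-negative $2$-form of mass $1$, supported in the $\delta$-neighborhood of $y$ and invariant under rotations about $y$. We take the same form for all $y$, up to rotation. Then $\sigma_y^\delta-\omega$ has a smooth primitive $\alpha^\delta_y$ which is a function of $a$ times $\dd\theta$. It equals $\alpha_y$ outside that neighborhood.

For $x\in X_k$ let $\sigma^\delta_x$ and $\alpha^\delta_x$ be the averages of these forms over the points $x_i$. The forms
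\[
\omega_{x,s}=\omega+s\,\dd\alpha^\delta_x=(1-s)\,\omega+s\,\sigma_x^\delta,\qquad 0\le s\le1-\delta,
\]
are symplectic. At $s=1-\delta$ each point has become a disk of area about $1/k$. Let $\Phi_{x,s}$ be the Moser isotopy, whose generating field $V_s$ is given by $\iota_{V_s}\omega_{x,s}=-\alpha_x^\delta$. It satisfies $\Phi_{x,s}^*\omega_{x,s}=\omega$. Write $\Phi_x=\Phi_{x,1-\delta}$.

Call $f\in\Ham$ \emph{rigid at $x$} if it coincides with a rotation near each $x_i$. For small $\delta$ we then have $f_*\omega_{x,s}=\omega_{fx,s}$, so we may define a family in $\Ham$ by
\[
A_x(f)=\big(\Phi_{fx}^{-1}\,f\,\Phi_x\big)_\delta .
\]
Clearly $A_x(f'f)=A_{fx}(f')A_x(f)$. The closed form $\alpha^\delta_{fx}-f_*\alpha^\delta_x$ does not depend on small $\delta$. It is the differential of a smooth function $F_{f,x}$, and
\[
\dd F_{f,x}=\frac1k\sum_i\big(\alpha_{fx_i}-f_*\alpha_{x_i}\big).
\]

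\begin{lem}\label{l:moser}
\begin{enumerate}
\item[(i)] $d(A_x(f),f)\le\osc F_{f,x}$. In particular, $A_x(f)$ defines an element of $\HH$.
\item[(ii)] If $f$ is isotopic to the identity relative to a neighborhood of $x$, then $A_x(f)=1$ in $\HH$.
\end{enumerate}
\end{lem}

For (i), note that $f\Phi_{x,s}f^{-1}$ is the Moser isotopy for the forms $\omega_{fx,s}$ and the primitive $f_*\alpha_x^\delta$. Hence the path $s\mapsto\Phi_{fx,s}^{-1}f\Phi_{x,s}f^{-1}$ is generated by the Hamiltonian $\pm F_{f,x}\circ\Phi_{fx,s}$. It starts at the identity, ends at $A_x(f)f^{-1}$, and has length at most $\osc F_{f,x}$.

For (ii), Moser's theorem lets us take the isotopy area-preserving. It is then generated by a Hamiltonian $H$ which is locally constant near $x$. For small $\delta$ the form $\omega_{x,1-\delta}$ equals $\delta\omega$ on the support of $\dd H$. With respect to this form the same isotopy is generated by $\delta H$, whose oscillation tends to zero.

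\subsection{Construction}

For $x\in X_k$, frame $x_i$ by the unit tangent to the round circle through $x_i,x_{i+1},x_{i+2}$, directed towards $x_{i+1}$. Indices are taken modulo $k$. A Hamiltonian isotopy $f_t$ is \emph{framed at $x$} if, near each $x_i$, the map $f_t$ is the rotation which carries the frame of $x$ to the frame of $f_tx$.

Every smooth path in $X_k$ is followed by a framed isotopy. By isotopy extension and Lemma~\ref{l:moser}(ii), $A_x(f_1)$ depends only on the homotopy class of the path. Two paths that induce the same mapping class differ, up to homotopy, by a loop of rotations. Such a loop is framed and ends at the identity.

Hence every orientation-preserving homeomorphism $g$ and every $x$ define an element $A(g,x)\in\HH$. It depends only on the isotopy class of $g$ relative to $x$, and $A(fg,x)=A(f,gx)A(g,x)$. We define $\rho_k=A(\cdot,z)$ on $\Gamma_k$. Then
\begin{equation}\label{e:cob}
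\rho_k\gamma(g,x)=A(\pi_{gx},z)^{-1}\,A(g,x)\,A(\pi_x,z).
\end{equation}

\medskip

Fix $g\in\Ham$ and a Hamiltonian isotopy $g_t$ ending at $g$. In the rest of this subsection, $C$ denotes constants that depend on this isotopy but not on $k$ or $x$. We estimate $d(A(g,x),g)$.

For $y\in S^2$ the form $\alpha_{gy}-g_*\alpha_y$ is closed on the disk $S^2\setminus\{gy\}$. Let $G(y,\cdot)$ be its primitive with mean zero. The function $G(y,w)$ is continuous off the graph $\{w=gy\}$. It is also bounded. Indeed, near the graph it is, up to bounded terms, the difference between the polar angle of $w$ about $gy$ and that of $g^{-1}w$ about $y$, and $g$ is a diffeomorphism. Moreover,
\begin{equation}\label{e:mean}
\int_{S^2}G(y,w)\,\dd y=0\qquad\text{for all }w.
\end{equation}
To check this, note that $\int\alpha_y\,\dd y$ is a rotation-invariant $1$-form, so it vanishes. Since $g$ preserves area, the left side of \eqref{e:mean} is a continuous function of $w$ with zero differential and zero mean.

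We claim that
\begin{equation}\label{e:step}
d(A(g,x),g)\le e(x):=\osc_w\Big(\frac1k\sum_iG(x_i,w)\Big)+\frac Ck .
\end{equation}
The angle through which $Dg_t(x_i)$ turns relative to the frame is bounded by $C$. Indeed, in a complex chart the frame defined by three points $a,b,c$ has argument $\arg(b-a)+\arg(c-a)-\arg(c-b)$, and a smooth isotopy turns the direction between two points by a bounded amount. We can therefore modify $g_t$ in the disks of radius $r$ about the $x_i$ to get a framed isotopy which follows the same path. After rescaling these disks to unit size, the modifications are bounded in $C^1$, together with their Hamiltonians, by a constant $C$ once $r$ is small. Let $\hat g$ be the endpoint of the new isotopy. Then $A(g,x)=A_x(\hat g)$, and $d(\hat g,g)\to0$ as $r\to0$.

Consider the $i$th summand of $F_{\hat g,x}$, that is, a primitive of $\alpha_{gx_i}-\hat g_*\alpha_{x_i}$. Outside the images of the small disks it equals $G(x_i,\cdot)$ up to a constant. On the image of the $j$th disk, $j\ne i$, the oscillations of both functions tend to zero with $r$. On the image of the $i$th disk both oscillations are at most $C$, since the new form vanishes near $gx_i$ and is of size at most $C/r$ elsewhere in that disk. Lemma~\ref{l:moser}(i) now gives \eqref{e:step} as $r\to0$.

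Next, suppose that $k\to\infty$ and that the empirical measures of the configurations $x$ converge weakly to $\omega$. Then $e(x)\to0$. To see this, split $G$ into a continuous function and a bounded function supported within distance $\epsilon$ of the graph. The averages of the first part converge to its integral uniformly in $w$. The averages and the integral of the second part are eventually $O(\epsilon^2)$, uniformly in $w$. So the assertion follows from \eqref{e:mean}. The law of large numbers and dominated convergence give
\[
\int_{X_k}e(x)\,\dd x\to0\qquad\text{as }k\to\infty .
\]

We now fix $k$ and iterate. By bi-invariance and \eqref{e:step}, $d(A(g^n,x),g^n)\le\sum_{j<n}e(g^jx)$. By Lemma~\ref{l:moser}(i) the norm of $A$ is bounded on compact families of paths, so $\|A(\pi_x,z)\|\le b(x)$ for a finite measurable function $b$. Equation \eqref{e:cob} gives
\[
d\big(\rho_k\gamma(g^n,x),g^n\big)\le b(x)+b(g^nx)+\sum_{j<n}e(g^jx).
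\]
The left side is also at most $C_kn$ for some $C_k$, because $\gamma(g,\cdot)$ takes finitely many values. Use the first bound where $b(x)$ and $b(g^nx)$ are at most $B$, and the second bound elsewhere. Letting $n\to\infty$ and then $B\to\infty$, we get $\varepsilon_k(g)\le\int e(x)\,\dd x$. This proves Proposition~\ref{p:soft}.

\subsection{Consequences}

Let $\mu$ be a homogeneous quasimorphism on $\Ham$ with Lipschitz constant $\ell$. Then $\mu\circ\rho_k$ is a homogeneous quasimorphism on $\Gamma_k$, and
\begin{equation}\label{e:approx}
|r_{\mu\circ\rho_k}(g)-\mu(g)|\le\ell\,\varepsilon_k(g).
\end{equation}
So $\mu$ is a pointwise limit of Gambaudo--Ghys quasimorphisms. Their restrictions to a finite set $Z$ form a linear subspace of $\RR^Z$, which is closed. This gives the `only if' part of Theorem~\ref{t:main}.

\medskip

Theorem~\ref{t:top} follows as well. Let $f=ugu^{-1}$, where $u$ is the given homeomorphism. Then
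\[
\gamma(f^n,ux)=\gamma(u,g^nx)\,\gamma(g^n,x)\,\gamma(u,x)^{-1}.
\]
Fix $k$ and choose $B$ such that $\|\rho_k\gamma(u,x)\|\le B$ off a set of measure $1/8$. By Markov's inequality, for each $n$ there is a configuration $x$ with the following properties: this bound holds at $x$ and at $g^nx$, and both $d(\rho_k\gamma(g^n,x),g^n)$ and $d(\rho_k\gamma(f^n,ux),f^n)$ are at most four times their means. Hence
\[
d(f^n,g^n)\le2B+4n\big(\varepsilon_k(f)+\varepsilon_k(g)\big)+o(n).
\]
Divide by $n$, let $n\to\infty$, and then let $k\to\infty$.

\section{Weighted spectral invariants}\label{S:floer}

\subsection{Tools}

We recall the link Floer theory of~\cite[Sections 4--7]{CHMSS}, with the action conventions of~\cite[Section 3]{PS2}. Let $\Lambda\subset S^2$ be a union of $K$ disjoint smooth circles. It is \emph{$\eta$-monotone}, where $\eta\ge0$, if there is $\lambda$ such that
\[
\Area(B)+2\eta\,(k_B-1)=\lambda
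\]
for every component $B$ of its complement, $k_B$ being the number of boundary circles of $B$. The configurations with one point on each circle form a torus $T$ in $\Sym^K(S^2)$. It is disjoint from the diagonal $\Delta$.

A \emph{chord} of a Hamiltonian $H$ is a $K$-tuple of trajectories which starts and ends on $T$. All Hamiltonians have mean zero. For non-degenerate $H$, the complex $CF(H)$ over $\CC$ is generated by capped chords. The action $\cA$ of a generator is the usual one, minus $\eta$ times the intersection number of the cap with $\Delta$. This corrected area is proportional to the Maslov index, and after inflation along $\Delta$ the theory is the ordinary Floer theory of a monotone torus. In particular $CF(H)$ is $\ZZ$-graded and finite-dimensional in each degree. Recapping gives an invertible operator $\zeta$ of degree $2$ which lowers the action by $\lambda$. We use three facts.

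\smallskip
\noindent(F1) The differential, the continuation maps and the product $CF(H)\otimes CF(H')\to CF(H\#H')$ count strips and triangles $u$ with boundary on $T$ which are holomorphic near $\Delta$. Their intersections with $\Delta$ are positive. Since their energy is non-negative,
\[
\cA(\text{output})\le\sum\cA(\text{inputs})-\eta\,(u\cdot\Delta)+\kappa .
\]
Here $\kappa$ is $0$ for the differential and the product, and $K\int_0^1\max(H_{\rm out}-H_{\rm in})\,\dd t$ for continuation, up to arbitrarily small errors.

\smallskip
\noindent(F2) Let $\bar H_t=-H_{1-t}$. The complex $CF^{j}(\bar H)$ is dual to $CF^{K-j}(H)$. The duality reverses chords and changes the sign of the action (see~\cite{LZ}).

\smallskip
\noindent(F3) In a suitable basis of $H_1(T)$ the disk potential is $x_1+\dots+x_K+(x_1\cdots x_K)^{-1}$, see~\cite[Theorem 5.11]{CHMSS}. The trivial local system is a non-degenerate critical point. Hence the homology $HF$ is the Clifford algebra of the Hessian~\cite{Cho,BC}. Thus there are anticommuting classes $e_1,\dots,e_K\in H^1(T;\CC)$ with $e_i^2=\zeta$ whose monomials $e_I$ form a basis of $HF$ over $\CC[\zeta^{\pm1}]$. For $H=0$ these monomials have spectral level at most $0$, and the unit has level $0$.

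\smallskip
Homogenizing the spectral invariant of the unit and dividing by $K$ gives the \emph{link quasimorphism} of $\Lambda$~\cite{CHMSS,PS1}. It is $1$-Lipschitz in Hofer's metric. If $H$ is autonomous and constant on each circle, its value on the time-one map is the average of these constants.

\subsection{Construction}

Consider paths in $\Sym^K(S^2)\setminus\Delta$ with endpoints on $T$. A \emph{weight} with constants $D,E>0$ is a real function $\Psi$ of such paths with the following properties.
\begin{enumerate}
\item[(W1)] $\Psi$ is invariant under homotopy through such paths, and changes sign when a path is reversed.
\item[(W2)] $|\Psi(pq)-\Psi(p)-\Psi(q)|\le D$ whenever $p$ and $q$ can be concatenated.
\item[(W3)] Inserting into a path a small loop around the smooth part of $\Delta$, that is, a half twist of two nearby points, changes $\Psi$ by at most $E$.
\end{enumerate}

\begin{prop}\label{p:weight}
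Suppose $\eta>0$ and let $\Psi$ be a weight. There is a Hofer-Lipschitz homogeneous quasimorphism $\mu$ on $\Ham$ such that, whenever $H$ generates $g$,
\[
\min\Psi-C_0\le\mu(g)\le\max\Psi+C_0,\qquad C_0=\frac{4K\lambda E}{\eta}+3D .
\]
The minimum and maximum are taken over the chords of $H$.
\end{prop}

For $0\le t\le\eta/E$, give each generator of $CF(H)$ the modified action $\cA_t=\cA+t\Psi$. Let $u$ be a strip or a triangle as in (F1). After a small perturbation it meets $\Delta$ in exactly $u\cdot\Delta$ points, transversally and in the smooth part. So its output is obtained from its input, or from its two inputs joined by a path in $T$, by homotopies and $u\cdot\Delta$ insertions of half twists. The weight changes by at most $E\,(u\cdot\Delta)$, plus $D$ for a triangle. Since $tE\le\eta$, the term $-\eta\,(u\cdot\Delta)$ in (F1) absorbs the first of these contributions. Therefore $\cA_t$ is a filtration, the continuation estimate holds for it unchanged, and the product raises it by at most $tD$.

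For a non-zero homogeneous class $\xi\in HF$, let $c_t(H;\xi)$ be the least $\cA_t$-level of a cycle representing $\xi$. We obtain
\begin{gather}
|c_t(H;\xi)-c_t(H';\xi)|\le K\int_0^1\max|H_s-H'_s|\,\dd s,\label{e:lip}\\
c_t(H\#H';\xi\xi')\le c_t(H;\xi)+c_t(H';\xi')+tD.\label{e:sub}
\end{gather}
By \eqref{e:lip} these numbers extend to degenerate Hamiltonians. Independence of auxiliary choices is proved as in~\cite[Section 6]{CHMSS}, since those choices do not affect chords or their weights. The same holds for invariance under homotopy of the Hamiltonian path: $c_t$ is continuous, and it takes values in finitely many translates of the action spectrum, which form a null set depending only on the homotopy class. Constant paths have weight zero, so $c_t(0;\xi)=c_0(0;\xi)$. We write $c_t(H)=c_t(H;1)$.

We claim that
\begin{equation}\label{e:gamma}
c_t(H)+c_t(\bar H)\le2K\lambda+2tD .
\end{equation}
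By (W1), the duality (F2) changes the sign of $\cA_t$. Linear algebra then provides a non-zero class $\xi$ of degree $K$ with $c_t(H;\xi)=-c_t(\bar H)$. Write
\[
\xi=\sum_Ia_I\,\zeta^{(K-|I|)/2}e_I ,
\]
where all $|I|$ have the parity of $K$, and choose $I$ with $a_I\neq0$. Conjugation by $e_j$ multiplies a monomial by a sign. Among monomials of a fixed parity, this sign records whether $e_j$ is a factor. So the $I$th term of $\xi$ is a linear combination of the elements $e_J\xi e_J^{-1}$. Multiplying by the inverse of that term, we express the unit as a linear combination of the products
\[
e_J\cdot\xi\cdot\zeta^{-|J|-(K+|I|)/2}\,e_Je_I .
\]
For $H=0$ the left factor has level at most $0$ and the right factor has level at most $2K\lambda$. Two applications of \eqref{e:sub} give $c_t(H)\le c_t(H;\xi)+2K\lambda+2tD$, which is \eqref{e:gamma}. Bounding a spectral norm through the algebra structure in this way goes back to~\cite{EP,KS}.

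By \eqref{e:sub} and \eqref{e:gamma}, $c_t$ is a quasimorphism on the universal cover of $\Ham$ with defect at most $2K\lambda+3tD$. Its homogenization $\bar c_t$ descends to $\Ham$, because $\pi_1(\Ham)$ is finite. It is Hofer-Lipschitz by \eqref{e:lip}. Take $t=\eta/E$ and put
\[
\mu=(\bar c_t-\bar c_0)/t .
\]
This differs from $(c_t-c_0)/t$ by at most $C_0$. For non-degenerate $H$ the latter number lies between $\min\Psi$ and $\max\Psi$, as we are comparing two filtrations on one complex. The same is true for any $H$, since chords of small perturbations of $H$ are close to chords of $H$ and so have the same weights. Proposition~\ref{p:weight} follows.

\section{Equidistributed links}\label{S:weyl}

\subsection{Quasimorphisms that vanish on twists}

\begin{prop}\label{p:weyl}
Let $\psi$ be a homogeneous quasimorphism on $\Gamma_k$ which vanishes on Dehn twists. Then $r_\psi$ is the pointwise limit of a sequence of Hofer-Lipschitz homogeneous quasimorphisms $\mu_K$. If $\psi$ is a Bestvina--Fujiwara quasimorphism, then in addition $|\mu_K(g)|\le C\,h(g)$.
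\end{prop}

In the proof, $C$ and $O(1)$ depend on $\psi$ only.

We begin with the links. Polar coordinates $(a,\theta)$ identify the sphere, off a meridian, with the open unit square. Place two disjoint congruent rectangles side by side in the square. Inside each of them place two disjoint congruent rectangles one above the other, and continue, alternating the directions, down to depth $m$. This gives $K=2^{m+1}-2$ rectangles. Their boundaries cut the sphere into disks, pairs of pants and one annulus. Choose the sizes so that these regions have areas $\lambda$, $\lambda/2$ and $3\lambda/4$ respectively. Now round the corners, keeping the areas and staying in disjoint thin annuli around the boundaries. The resulting link is $\eta$-monotone, with
\begin{equation}\label{e:eta}
\eta=\lambda/8,\qquad K\lambda\le2 .
\end{equation}

The empirical measures of the configurations in $T$ converge weakly to $\omega$ as $K\to\infty$, uniformly over $T$. Indeed, fix a depth $j$. The rectangles of that depth have sides at most $2^{-\lfloor j/2\rfloor}$. They have equal areas and contain equal numbers of circles. As $K\to\infty$ they contain all but a vanishing proportion of the area and of the circles.

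\medskip

Next we define a weight. Call a configuration in $X_k$ \emph{placed} if its points lie on $k$ distinct circles of the link. Let $q$ be a path of placed configurations. It is homotopic to a loop followed by a path in which every point makes less than one turn along its circle. The loop pushes points around disjoint simple closed curves, so its class is a product of commuting Dehn twists, on which $\psi$ vanishes. The remaining path is homotopic, inside the thin annuli, to a bounded number of moves, because the sides of the rectangles are round arcs. Hence $|\psi([q])|\le C$, independently of $K$.

Let $p$ be a path in $X_k$ with placed endpoints. By the previous paragraph, $\psi([p])$ varies by at most $C$ under homotopies through such paths. Let $\psi^\circ(p)$ be the midpoint between its infimum and supremum over the homotopy class. For a path $p$ with $K$ strands and endpoints on $T$, put
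\[
\Psi(p)=\text{the average of }\psi^\circ(p_i)\text{ over all ordered $k$-tuples $i$ of distinct strands}.
\]
Property (W1) is clear, and (W2) holds with $D=C$ because $\psi^\circ(p)=\psi([p])+O(1)$.

For (W3), compare $pq$ with $p\sigma q$, where $\sigma$ is a small half twist. Index the tuples by their positions at the end of $p$. A tuple which contains neither of the two exchanged points contributes equally to both averages. Any other tuple $i$ contributes
\[
\psi([p_i])+\psi([q_i])+O(1)\qquad\text{and}\qquad\psi([p_i])+\psi([q_{\sigma(i)}])+O(1)
\]
respectively. Here we used that $\sigma_i$ is homotopic to a bounded number of moves. Since $\sigma$ permutes these tuples, the main terms cancel in the sum. These tuples form a proportion at most $2k/K$ of all tuples. So (W3) holds with $E=C/K$.

By \eqref{e:eta}, the constant $C_0=32KE+3D$ of Proposition~\ref{p:weight} is bounded independently of $K$. Let $\mu_K$ be the resulting quasimorphism.

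\medskip

Fix $g$ and $n$, and take a Hamiltonian generating $g^n$. If one of its chords starts at $x\in T$, then its weight is, up to $O(1)$, the average of $\psi(\gamma(g^n,x_i))$ over the $k$-tuples $x_i$ of points of $x$. The function $\psi(\gamma(g^n,\cdot))$ is bounded and continuous almost everywhere. By equidistribution these averages converge to its integral as $K\to\infty$, uniformly over the chords. The integral is $n\,r_\psi(g)+O(1)$. Proposition~\ref{p:weight} gives
\[
\limsup_{K\to\infty}|\mu_K(g^n)-n\,r_\psi(g)|\le C .
\]
Dividing by $n$ and letting $n\to\infty$ shows that $\mu_K(g)\to r_\psi(g)$.

For the entropy bound, fix $K$ and let $n\to\infty$ instead. The placed configurations form a compact subset of $X_k$, so Lemma~\ref{l:entropy} bounds the weights of all chords. This completes the proof of Proposition~\ref{p:weyl}.

\begin{rem}
Nesting is essential for this argument. For a link bounding $K$ disjoint disks, as in~\cite{PS2}, one complementary region has $K$ boundary circles. This forces $\eta/\lambda=O(1/K)$, and then $C_0$ grows linearly in $K$.
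\end{rem}

\subsection{The general case}

Let $\psi$ be any homogeneous quasimorphism on $\Gamma_k$. We cancel its values on Dehn twists with the help of Section~\ref{S:soft}.

For large $N$ let $\psi_N$ be the average of the pullbacks of $\psi$ under all forgetful maps $\Gamma_N\to\Gamma_k$, one for each ordered $k$-tuple of marked points. Then $r_{\psi_N}=r_\psi$. Consider the Dehn twist along a curve with $m$ marked points on one side, of the handedness specified below. Twists in $\Gamma_k$ along curves that induce the same partition of the marked points are conjugate. Hence the value of $\psi_N$ on this twist is a number $P(m)$ which depends only on $m$. It is a fixed linear combination of the probabilities that a random $k$-tuple is split in a prescribed way. So $P$ is a polynomial in $m/N$ of degree at most $k$, with coefficients bounded independently of $N$. It satisfies
\[
P(m)=P(N-m),\qquad P(0)=P(1)=0 .
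\]
For $1\le j\le N-1$ put $w_j=N\big(P(j+1)-2P(j)+P(j-1)\big)$, and let $w_0=0$. Then $w_j=w_{N-j}$ and $\sum w_j=0$. Moreover, $w_1=O(1/N)$, and $w_j-w_{j-1}=O(1/N^2)$ for $j\ge2$.

For $1\le j\le N/2$, the parallels $a=j/N,\,(j+1)/N,\dots,(N-j)/N$ form an $\eta$-monotone link with $\eta=(j-1)/2N$. Let $m_j$ be its link quasimorphism, and define
\[
\nu_N=\sum_{1\le j\le N/2}(w_j-w_{j-1})\,(N-2j+1)\,m_j .
\]
The Lipschitz constant of $\nu_N$ is bounded independently of $N$. On the time-one map of a function $H(a)$ it takes the value $\sum_jw_jH(j/N)$. No normalization of $H$ is needed, since $\sum w_j=0$. For $H(a)=\max(m/N-a,0)$, summation by parts shows that this value is $P(m)$.

Let $\tau$ be an area-preserving twist, supported in an annulus which avoids $z$ and has $m$ marked points on one side, $1\le m\le N-1$. The member of the family $A_z(\tau)$ with index $\delta$ is a twist in an annulus of area $O(\delta)$, which bounds a disk of area $m/N+O(\delta)$. For one of the two choices of handedness, which is the one we fix, it is conjugate to the time-one map of a function of $a$ that is uniformly $O(\delta)$-close to $\max(m/N-a,0)$. Therefore $\nu_N(A_z(\tau))=P(m)$.

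Up to isotopy relative to a neighborhood of $z$, the framed representative of the class of $\tau$ differs from $\tau$ by twists around single marked points. These commute with $\tau$ and with each other, and $\nu_N\circ A_z$ takes the value $P(1)=0$ on them. We conclude that
\[
\varphi_N=\psi_N-\nu_N\circ\rho_N
\]
vanishes on all Dehn twists. By \eqref{e:approx},
\[
r_\psi(g)=r_{\varphi_N}(g)+\nu_N(g)+O(\varepsilon_N(g)).
\]
Given a finite set $Z$, first choose $N$ so that the error is small on $Z$, and then apply Proposition~\ref{p:weyl} to $\varphi_N$. This approximates $r_\psi$ on $Z$, as closely as we wish, by Hofer-Lipschitz homogeneous quasimorphisms. Their restrictions form a linear subspace of $\RR^Z$, so one of them agrees with $r_\psi$ on $Z$. The proof of Theorem~\ref{t:main} is complete.

\medskip

Corollary~\ref{c:growth} follows by a version of Bavard's duality (compare~\cite{Ba,Ka}). Let $|f|$ be the infimum of $m+d(f,f')$ over all $m\ge0$ and all products $f'$ of $m$ commutators. This is a conjugation-invariant norm, and (b) says that $\lim|g^n|/n>0$. Every Hofer-Lipschitz homogeneous quasimorphism is bounded by a multiple of $|\cdot|$. So (a) implies (b) by Theorem~\ref{t:main}.

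Conversely, consider sequences $(f_n)$ in $\Ham$ with $|f_n|=O(n)$, modulo those with $|f_n|=o(n)$. They form an abelian group with the norm $\limsup|f_n|/n$. If (b) holds, the Hahn--Banach theorem gives a real homomorphism $\chi$ on this group which is bounded by the norm and does not vanish on $(g^n)$. Put $\mu(f)=\chi((f^n))$. This function is homogeneous and bounded by $\|f\|$. Its defect is at most $1$, since $(ff')^nf'^{-n}f^{-n}$ is a product of at most $n$ commutators. Theorem~\ref{t:main} now gives (a).

\section{Chaotic curves}

It remains to prove Theorem~\ref{t:chaos}. Suppose that $\mu$ is a Hofer-Lipschitz homogeneous quasimorphism with $|\mu|\le C\,h$. It vanishes on autonomous maps, so on a product of $m$ of them it is at most $m$ times its defect. Hence there is $c_0>0$ such that every $f$ is $c_0|\mu(f)|$-chaotic. In part (i), Proposition~\ref{p:weyl} provides such a $\mu$ with $\mu(g)\ne0$. For small $c$ we have $|\mu|\ge n|\mu(g)|/2$ on the ball of radius $cn$ about $g^n$, and (i) follows.

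For part (ii) we also need $\mu$ to vanish on the stabilizer of $L$, as in~\cite{Kh1}. Let $a_1,a_2$ be the areas of the two components of $\Sigma\setminus L$. Take a large integer $K_1$ and a number $\lambda$ slightly smaller than $a_1/K_1$. Let $K_2$ be the largest integer with $K_2\lambda<a_2$, and put $K=K_1+K_2$. We may assume that $K_1,K_2\ge3$ and $a_1+a_2-K\lambda<\lambda$. Choose $K_i$ disjoint closed disks of area $\lambda$ in the interior of the $i$th component.

Cap off the boundary of $\Sigma$ with disks so small that the complement of the $K$ chosen disks in the resulting sphere still has area less than $\lambda$. After rescaling, the boundaries of the chosen disks form an $\eta$-monotone link in $S^2$ with $\eta>0$. Extension by the identity embeds $\Ham(\Sigma)$ in $\Ham$. It preserves entropy and autonomous maps, and it does not increase Hofer's norm.

Mark one point in each chosen disk. A path with endpoints on $T$, closed up inside the disks, determines a mapping class of the sphere with $K$ marked points. Let $\Psi$ be the value on this class of a non-zero Bestvina--Fujiwara quasimorphism $\psi$. Since $\psi$ vanishes on half twists, $\Psi$ is a weight, with $D$ and $E$ equal to the defect of $\psi$. Let $\mu$ be given by Proposition~\ref{p:weight}. Applying that proposition to iterates, we obtain three properties.
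\begin{itemize}
\item $|\mu|\le C\,h$, by Lemma~\ref{l:entropy}.
\item $\mu(s)=0$ if $s(L)=L$. Indeed, the class of any chord of $s^n$ preserves $L$, which has at least three marked points on each side. So this class is reducible.
\item $\mu(g)\ne0$ for some $g\in\Ham(\Sigma)$. To find $g$, take a pure class $\beta$ with $\psi(\beta)\neq0$. The chosen disks lie in one larger disk in $\Sigma$. Realize $\beta$ by an area-preserving map $g$ which is supported in the larger disk and is the identity on the chosen ones. All chords of $g^n$ have class $\beta^n$, so $\mu(g)=\psi(\beta)$.
\end{itemize}

If $f(L)$ is within distance $cn$ of $g^n(L)$, then $f=ug^ns$ with $\|u\|\le2cn$ and $s(L)=L$. For small $c$ and large $n$ it follows that $|\mu(f)|\ge n|\mu(g)|/2$. Decreasing $c$ if necessary, we conclude that $f$ is $cn$-chaotic. In particular $f$ is not the identity, so the distance from $L$ to $g^n(L)$ exceeds $cn$.

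\end{document}
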